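\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{case}{Case}
\newtheorem{step}{Step}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\jJ}{\mathcal{J}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hilb}{\operatorname{Hilb}}

\title[Separation of tangent directions]{A note on separation of tangent directions by adjoint linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fujita's conjecture predicts that $K_X+mL$ is very ample for $m\ge n+2$, where $L$ is an ample divisor on a smooth projective $n$-fold $X$. We prove that, for $m\ge n+5n^{2/3}$, this linear system separates two independent tangent directions at every point of $X$. The leading term of the bound is optimal.
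\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and result}
One of the intended applications of the Bogomolov-Gieseker type inequality conjectured in~\cite{BMT}, and studied in~\cite{Toda}, was the three dimensional case of the following conjecture of Fujita~\cite{Fuj}.

\begin{conj}\label{conj:intro}
Let $X$ be a smooth projective variety of dimension $n$ over $\mathbb{C}$, and $L$ an ample divisor on $X$. Then $K_X+mL$ is globally generated for $m\ge n+1$, and very ample for $m\ge n+2$.
\end{conj}

By~\cite{BBMT}, the inequality implies that $K_X+6L$ is very ample when $n=3$. However it fails on some 3-folds~\cite{Sch}, and the corrected version proved in~\cite{LLPZ} contains a constant which depends on the polarized variety.

The first half of Conjecture~\ref{conj:intro} has recently been proved in~\cite{OAI}. The second half is known for surfaces~\cite{Rei}. In arbitrary dimension, $|K_X+mL|$ separates distinct points once $m$ exceeds a quadratic function of $n$ by Angehrn-Siu~\cite{AS}, and a function of size $1.777n+O(\sqrt{n})$ by Han~\cite{Han}. The remaining difficulty concerns tangent vectors. In this note we separate two tangent directions, at every point and with asymptotically the conjectured value of $m$. We set $e_d=(1+1/d)^d$.

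\begin{thm}\label{thm:intro}
Let $X$ be a smooth projective variety of dimension $n\ge 2$, and $L$ an ample divisor on $X$. Suppose that the integer $m$ satisfies
\begin{align}\label{assum}
m>(n+1)\,2^{1/(D+1)}\frac{e_n}{e_{D+1}}+\sum_{d=1}^{D}d\,2^{1/d}
\end{align}
for some integer $1\le D\le n-1$. This holds in particular if
\begin{align*}
m\ge n+5n^{2/3}.
\end{align*}
Then for every $x\in X$, there are two sections of $K_X+mL$ which vanish at $x$ and have linearly independent differentials at $x$.
\end{thm}

The conclusion is false for $(\mathbb{P}^n,\oO(1))$ and $m=n+1$, so the leading term $n$ cannot be lowered. For $n=3$ and $D=1$, the right hand side of (\ref{assum}) is less than $8$. Combined with the global generation proved in~\cite{OAI}, the theorem gives the following.

\begin{cor}\label{cor:intro}
If $m\ge n+5n^{2/3}$, the differential of the morphism defined by $|K_X+mL|$ has rank at least two at every point. If $n=3$ and $m\ge 8$, this morphism contracts at most one tangent direction at each point.
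\end{cor}

The theorem falls short of Conjecture~\ref{conj:intro} in two respects. It gives two tangent directions out of $n$, and the bound has an error term. We do not obtain very ampleness for any $n\ge 3$. Remark~\ref{rmk:three} explains where the argument stops.

For $n\ge 3$, the published bounds known to us which separate tangent vectors and depend only on $n$ either use a further copy of the canonical divisor, as in~\cite{Dem}, \cite{Siu}, or apply at a general point, as in~\cite{EKL}. Our approach is not to prescribe a tangent vector. We fix one function $t$ vanishing at $x$, and ask that the subscheme defined by a multiplier ideal be \textit{ramified} over the $t$-line. This condition is closed in families, and it holds automatically when the subscheme has dimension at least two. On a curve without embedded points it can be seen in the nearby fibers of $t$. It can therefore be preserved while the subscheme is cut down, whatever its singularities are.

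We cut down in two stages. The first one adapts the method of~\cite{OAI}, to which we owe the exponential functional, its minimization over flags, and the use of a uniform restriction estimate together with the Brunn-Minkowski inequality. The second one adapts the specialization argument of~\cite{AS}. We prove all the statements needed in both stages, so Theorem~\ref{thm:intro} does not depend on the results of these papers.

\subsection{Notation and convention}
We work over $\mathbb{C}$, and $X$, $L$, $n$ are as in Theorem~\ref{thm:intro}. We set $R_k=H^0(X,kL)$ and $N_k=\dim R_k$, and fix $a\ge1$ such that $kL$ is very ample for all $k\ge a$. Then $kL$ separates $\lfloor k/a\rfloor$-jets at every point for $k\ge a$. The subscheme defined by an ideal $I$ is denoted by $V(I)$, and the ideal of a subscheme $Z$ by $I_Z$.

A divisorial valuation is a positive multiple $v$ of $\ord_E$, for a prime divisor $E$ over $X$. Its log discrepancy is denoted by $A(v)$, and its center is regarded as a closed subvariety of $X$. For an effective $\mathbb{Q}$-divisor $\Delta$ and an ideal $\fa$, the stalk at $y$ of the multiplier ideal $\jJ(\Delta;\fa^c)$ consists of the germs $f$ such that
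\begin{align*}
v(f)>v(\Delta)+c\,v(\fa)-A(v)
\end{align*}
for every divisorial $v$ whose center contains $y$. It is enough to test the divisors on one log resolution. We refer to~\cite[Chapter~9]{Laz} for Nadel vanishing and the restriction theorems. We also use the summation formula (\cite{Tak}, \cite{JM})
\begin{align}\label{sum}
\jJ(\Delta;(\fa+\fb)^c)=\sum_{c_1+c_2=c}\jJ(\Delta;\fa^{c_1}\fb^{c_2}).
\end{align}

Let $\pi\colon Y\to X$ be a smooth projective birational model, with a simple normal crossing divisor $\sum E_j$ containing the exceptional locus. An irreducible component $S$ of $E_1\cap\cdots\cap E_r$ and real weights $u_1,\ldots,u_r>0$ define a \textit{monomial valuation} $u$, with center $\pi(S)$ and $A(u)=\sum u_jA(\ord_{E_j})$. We allow $r=0$, which gives the trivial valuation with center $X$. The value of $u$ on a fixed function is continuous in the weights, and $u$ is divisorial if $r>0$ and the weights are rational. (cf.~\cite{JoMu}.) If the center of a divisorial or monomial valuation $u$ contains $x$, then
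\begin{align}\label{izumi}
u(f)\le A(u)\ord_x(f),
\end{align}
because the log canonical threshold of $f$ at $x$ is at least $1/\ord_x(f)$.

\section{Proof of Theorem~\ref{thm:intro}}

\subsection{Some lemmas}
We fix a point $x\in X$, and a regular function $t$ on a neighborhood of $x$ with $t(x)=0$. We say that an ideal $I$ is \textit{ramified} if
\begin{align*}
\dim_{\mathbb{C}}\oO_{X,x}/(I+(t))\ge 2.
\end{align*}
Equivalently, $V(I)\cap V(t)$ contains a subscheme of length two supported at $x$. Any ideal contained in a ramified ideal is ramified. If $I$ is not ramified, then at $x$ we have either $I=\oO_X$ or $I+(t)=\fm_x$. In particular, $I$ is ramified whenever $\dim_xV(I)\ge2$.

We say that an effective $\mathbb{Q}$-divisor $\Delta$ is \textit{good} if $\jJ(\Delta)$ is ramified, and there is an ideal $I\supset\jJ(\Delta)$ which is not ramified and agrees with $\jJ(\Delta)$ on a punctured neighborhood of $x$.

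\begin{lem}\label{lem:nadel}
Suppose that there is a good divisor $\Delta\sim_{\mathbb{Q}}cL$ with $c<m$. Then $K_X+mL$ has a section $s$ such that $s(x)=0$ and $ds(x)\notin\mathbb{C}\,dt(x)$.
\end{lem}

\begin{proof}
Let $\jJ=\jJ(\Delta)$, and let $I$ be as above. Replacing $I$ by $I\cap\fm_x$, we may assume that $I+(t)=\fm_x$. We extend $I$ to $X$ by setting $I=\jJ$ away from $x$. Since $\jJ$ is ramified, Nakayama's lemma gives $\jJ+(t)+\fm_x^2\neq\fm_x$. Hence there is a germ $f\in I$ which does not lie in $\jJ+(t)+\fm_x^2$. By Nadel vanishing, the map
\begin{align*}
H^0(X,\oO_X(K_X+mL)\otimes I)\to I/\jJ
\end{align*}
is surjective. Any section mapping to the class of $f$ has the required property.
\end{proof}

\begin{lem}\label{lem:closed}
Let $B$ be a variety and $c>0$. Let $\fa$ be an ideal on $X\times B$ whose restrictions $\fa_b\subset\oO_X$ are all non-zero. Then
\begin{align*}
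\Sigma=\{(b,Z)\in B\times\Hilb^2(X) : \jJ(\fa_b^c)\subset I_Z\}
\end{align*}
is Zariski closed.
\end{lem}

\begin{proof}
Let $B'$ be a resolution of an irreducible component of the closure of $\Sigma$. We pull back $\fa$ and the universal subscheme to an ideal $\fa'$ and a subscheme $\zZ$ of $X\times B'$. By the restriction theorems, we have
\begin{align}\label{restr}
\jJ((\fa'_b)^c)\subset\jJ((\fa')^c)\cdot\oO_{X\times\{b\}}
\end{align}
for all $b\in B'$, with equality for general $b$. So the map $\jJ((\fa')^c)\to\oO_{\zZ}$ vanishes on the fibers over a dense subset of $B'$. As $\zZ$ is finite and flat over $B'$, this map is zero. Now (\ref{restr}) shows that the whole of $B'$ maps into $\Sigma$.
\end{proof}

\begin{lem}\label{lem:uniform}
For every $\epsilon>0$ there is $j_1$ such that, for every $j\ge j_1$ and every subvariety $W\subset X$ of dimension $d\ge1$, the image of $R_j\to H^0(W,jL|_W)$ has dimension at least $(1-\epsilon)j^d/d!$.
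\end{lem}

\begin{proof}
We embed $X$ by $aL$. The subvarieties of degree at most $a^n$ are fibers of finitely many flat families. For them, the assertion follows from Serre vanishing, the Riemann-Roch theorem and $L^d\cdot W\ge1$.

If $W$ has degree greater than $a^n$, a general projection maps it birationally onto a hypersurface of the same degree in $\mathbb{P}^{d+1}$. Hence for $q\ge a^n$, the image of $R_{aq}$ has dimension at least
\begin{align*}
\sum_{i=0}^{a^n-1}\binom{q-i+d}{d}\ge\frac{a^n(q-a^n)^d}{d!}.
\end{align*}
We take $q=\lfloor j/a\rfloor-1$, and multiply by a section of $(j-aq)L$ which does not vanish identically on $W$.
\end{proof}

\subsection{Ramified multiplier ideals of small dimension}
The purpose of this subsection is to prove the following proposition.

\begin{prop}\label{prop:small}
Let $1\le D\le n-1$, and let $\mu$ be a rational number with
\begin{align}\label{mu}
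\mu>(n+1)\,2^{1/(D+1)}\frac{e_n}{e_{D+1}}.
\end{align}
Then there is an effective $\Delta\sim_{\mathbb{Q}}\mu L$ such that $\jJ(\Delta)$ is ramified and $\dim_xV(\jJ(\Delta))\le D$.
\end{prop}

We first set up a minimization problem. Take $k\ge a$ and write $N=N_k$. For a complete flag $V_\bullet=(V_1\subset\cdots\subset V_N)$ of $R_k$, let $\fb_i$ be the base ideal of $V_i$, so that $\fb_N=\oO_X$. For a valuation $v$, we set
\begin{align*}
\ell_i(v)=\frac{\mu}{k}\,v(\fb_i).
\end{align*}
For $w\in\mathbb{Q}^N$, we consider the rational polytope
\begin{align*}
Q(w)=\Bigl\{c\in\mathbb{R}^N_{\ge0} : \sum c_i=1,\ \sum c_iw_i\ge0\Bigr\}.
\end{align*}
If it is non-empty, we choose $q\ge1$ such that $qQ(w)$ has integral vertices, and define
\begin{align}\label{def:a}
\fa=\sum_{c\in qQ(w)\cap\mathbb{Z}^N}\prod_i\fb_i^{c_i},\qquad
\jJ(V_\bullet,w)=\jJ(\fa^{\mu/qk}).
\end{align}
The ideal $\fa$ is the base ideal of a subspace of $R_{qk}$, and
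\begin{align}\label{value}
\frac{\mu}{qk}\,v(\fa)=\min_{c\in Q(w)}\sum c_i\ell_i(v).
\end{align}
So $\jJ(V_\bullet,w)$ is independent of $q$, and can only become smaller when $w$ is decreased. If $Q(w)$ is empty, we set $\jJ(V_\bullet,w)=0$.

We write $w'<w$ if $w'_i<w_i$ for all $i$. For $w\in\mathbb{R}^N$, we call the pair $(V_\bullet,w)$ \textit{admissible} if $\jJ(V_\bullet,w')$ is ramified for every rational $w'<w$. Finally we set
\begin{align*}
F(w)=\frac1N\sum_{i=1}^Ne^{-w_i},\qquad
z_k=\inf\{F(w) : (V_\bullet,w)\text{ is admissible}\}.
\end{align*}
Since $w=0$ is admissible for any flag, we have $z_k\le1$.

\begin{lem}\label{lem:dominate}
Let $e\ge0$, and let $(V_\bullet,w)$ be a pair such that, for every rational $w'<w$, the scheme $V(\jJ(V_\bullet,w'))$ contains $x$ and has dimension at least $e$ there. Then there is a monomial valuation $u$, whose center contains $x$ and has dimension at least $e$, such that
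\begin{align}\label{dominate}
w_i\le\ell_i(u)-A(u),\qquad 1\le i\le N.
\end{align}
\end{lem}

\begin{proof}
If all $w_i\le0$, we take the trivial valuation. Otherwise $Q(w')$ is non-empty for rational $w'<w$ close to $w$. By the assumption and (\ref{value}), there is a divisorial valuation $v$, whose center contains $x$ and has dimension at least $e$, such that $\sum c_i\ell_i(v)\ge A(v)$ on $Q(w')$. By the duality of linear programming, there is $\lambda\ge0$ such that
\begin{align*}
\ell_i(v)-\lambda w_i'\ge A(v),\qquad 1\le i\le N.
\end{align*}
As $\ell_N(v)=0$, we have $\lambda>0$. Rescaling $v$, we may assume $\lambda=1$.

We fix a log resolution $(Y,\sum E_j)$ of the ideals $\fb_i$, and let $u'$ be the monomial valuation with weights $v(E_j)$ at the smallest stratum containing the center of $v$ on $Y$. Then $\ell_i(u')=\ell_i(v)$ and $A(u')\le A(v)$, and the center of $u'$ contains that of $v$. So (\ref{dominate}) holds for $w'$ and $u'$. The case $i=N$ gives $A(u')\le-w_N'$, which bounds the weights of $u'$. We let $w'$ tend to $w$, and pass to a subsequence along which the stratum is constant and the weights converge. The center can only grow in the limit, so the limit valuation has the required properties.
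\end{proof}

\begin{lem}\label{lem:min}
We have the following:

(i) The infimum $z_k$ is attained.

(ii) We have $\liminf_{k\to\infty}z_k>0$.

(iii) Let $u$ be a monomial valuation whose center contains $x$ and has dimension at least two. Then for every basis $s_1,\ldots,s_N$ of $R_k$, we have
\begin{align*}
\sum_{i}\exp\Bigl(A(u)-\frac{\mu}{k}u(s_i)\Bigr)\ge N_kz_k.
\end{align*}
\end{lem}

\begin{proof}
For a fixed rational $w'$, the flags for which $\jJ(V_\bullet,w')$ is ramified form a Zariski closed set, by Lemma~\ref{lem:closed}. Hence the set of admissible pairs is closed in the Euclidean topology. Let $(V_\bullet,w)$ be admissible with $F(w)\le1$, and take $u$ as in Lemma~\ref{lem:dominate} with $e=0$. We have $w_i\ge-\log N$ for all $i$, so $A(u)\le-w_N\le\log N$. By (\ref{izumi}) and (\ref{dominate}), the $w_i$ are also bounded above in terms of $k$. This proves (i).

As $kL$ separates $\lfloor k/a\rfloor$-jets, there is $c_0>0$ such that, for large $k$, the sections with $\ord_x>k/\mu$ form a subspace of codimension at least $c_0N$. For $i>(1-c_0)N$, the space $V_i$ is not contained in this subspace. Then (\ref{izumi}) gives $\ell_i(u)\le A(u)$, hence $w_i\le0$. So $F(w)\ge c_0$, which proves (ii).

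In (iii), we may assume that $u$ is non-trivial. We order the basis so that $u(s_i)$ is non-increasing, take the associated flag, and set $w_i=\mu u(s_i)/k-A(u)$. Given a rational $w'<w$, a small change of the weights of $u$ gives a divisorial valuation $v$ with the same center and $w'_i\le\ell_i(v)-A(v)$. By (\ref{value}), the ideal $\jJ(V_\bullet,w')$ vanishes on this center, so it is ramified. Therefore $(V_\bullet,w)$ is admissible, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
We let $k$ run through a sequence along which $z_k$ tends to its lower limit. For each such $k$, we take an admissible pair $(V_\bullet,w)$ with $F(w)=z_k$.

It is enough to find, for one $k$, a rational $w'<w$ with
\begin{align*}
\dim_xV(\jJ(V_\bullet,w'))\le D.
\end{align*}
Indeed, we may take $qk>\mu$ in (\ref{def:a}). If $G$ is a general member of the linear system with base ideal $\fa$, then $\Delta=(\mu/qk)G$ satisfies $\jJ(\Delta)=\jJ(V_\bullet,w')$.

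Suppose that there is no such $w'$. By Lemma~\ref{lem:dominate}, there is a monomial valuation $u$ satisfying (\ref{dominate}), whose center $W$ contains $x$ and has dimension $d\ge D+1\ge2$. We derive a contradiction for large $k$. In what follows, $o(1)$ denotes a quantity which tends to zero as $k\to\infty$, uniformly in $u$, $W$ and the other choices made.

\begin{step}
Initial exponents.
\end{step}

Let $\pi\colon Y\to X$ and $S\subset E_1\cap\cdots\cap E_r$ be the model and the stratum defining $u$. There is a dense smooth open subset $W^\circ\subset W$ with the following properties:
\begin{itemize}
\item The function $t$ is regular on $W^\circ$, and $dt|_{W^\circ}$ has constant rank.
\item Every $y\in W^\circ$ is the image of a point $p\in S$ at which $S\to W$ is smooth, and which lies on no $E_j$ with $j>r$.
\end{itemize}
Let $\zZ\subset\Hilb^2(X)$ be the irreducible variety of pairs $Z=(y,\mathbb{C}\xi)$, where $y\in W^\circ$, $0\neq\xi\in T_yW$ and $dt(\xi)=0$. As $d\ge2$, it maps onto $W^\circ$.

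We fix $Z\in\zZ$, and a point $p$ as above. We choose $\tau_1,\ldots,\tau_d\in\fm_y$ which restrict to local coordinates on $W$ with $\xi=\partial/\partial\tau_d$. We complete their pull-backs to local coordinates $(\zeta_1,\ldots,\zeta_{n-d},\tau_1,\ldots,\tau_d)$ at $p$, where $E_j=\{\zeta_j=0\}$ for $j\le r$. For a monomial $\zeta^\alpha\tau^\beta$, we set
\begin{align*}
u(\alpha)=\sum_{j=1}^ru_j\alpha_j,\qquad
|\beta|=\beta_1+\cdots+\beta_{d-1}+\tfrac12\beta_d.
\end{align*}
We order the exponents $(\alpha,\beta)$ first by $u(\alpha)$, then by $|\beta|$, and then lexicographically. This is a well-ordering compatible with addition.

We trivialize $L$ near $y$. For a non-zero $s\in R_i$, let $\nu(s)$ be the smallest exponent in the Taylor series of $\pi^*s$ at $p$, and let $H_i=\nu(R_i\setminus\{0\})$. On any subspace of $R_i$, the number of values of $\nu$ equals the dimension. In particular
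\begin{align*}
\#H_i=N_i,\qquad H_i+H_{i'}\subset H_{i+i'}.
\end{align*}

Let $B_i=\{\beta : (0,\beta)\in H_i\}$. The restriction of $\pi^*s$ to $S$ is a power series in $\tau$ alone, namely that of $s|_W$. So $B_i$ is the set of initial exponents of the non-zero restrictions $s|_W$, and $\#B_i$ is the dimension of the image of $R_i$ in $H^0(W,iL|_W)$. Moreover, for $j_0=2an$ we have
\begin{align}\label{cube}
\{0,1\}^d\subset B_{j_0}.
\end{align}
Indeed $j_0L$ separates $2n$-jets, while $|\beta|<n$ on $\{0,1\}^d$ and $|\beta|>n$ for every monomial of degree greater than $2n$.

We set
\begin{align*}
j=\lfloor k/(n+1)\rfloor,\qquad k'=k-j-j_0,\qquad
\omega_\alpha=\exp\Bigl(A(u)-\frac{\mu}{k}u(\alpha)\Bigr),
\end{align*}
and consider the slices
\begin{align*}
P_\alpha=\{\beta : (\alpha,\beta)\in H_k\},\qquad
P'_\alpha=\{\beta : (\alpha,\beta)\in H_{k'}\}.
\end{align*}
The function $\nu$ takes $i$ values on $V_i$, and each of them satisfies $u(\alpha)\ge u(\fb_i)$. So the $i$-th largest of the numbers $u(\alpha)$, for $(\alpha,\beta)\in H_k$, is at least $u(\fb_i)$. By (\ref{dominate}), we obtain
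\begin{align}\label{upper}
\sum_\alpha\omega_\alpha\,\#P_\alpha\le N_kz_k.
\end{align}
Next we apply Lemma~\ref{lem:min} (iii) in degree $k'$, to the valuation $(k'/k)u$ and a basis with distinct initial exponents. Since $(k'/k)A(u)\le A(u)$, we obtain
\begin{align}\label{lower}
\sum_\alpha\omega_\alpha\,\#P'_\alpha\ge N_{k'}z_{k'}\ge\frac{1-o(1)}{e_n}\,N_kz_k.
\end{align}
The last inequality follows from $N_{k'}/N_k\to(n/(n+1))^n$, Lemma~\ref{lem:min} (ii), and our choice of the sequence of $k$.

\begin{step}
For large $k$, we have
\begin{align}\label{mean}
\frac{\mu}{k}\sum_{(\alpha,\beta)\in H_k}\omega_\alpha|\beta|>d\sum_{(\alpha,\beta)\in H_k}\omega_\alpha.
\end{align}
\end{step}

We fix $\alpha$, and write $\rho=(\#P_\alpha)^{1/d}$ and $b=(\#B_j)^{1/d}$. By (\ref{cube}), the set $P_\alpha$ contains $P'_\alpha+B_j+\{0,1\}^d$. Hence
\begin{align*}
(P'_\alpha+[0,1]^d)+(B_j+[0,1]^d)\subset P_\alpha+[0,1]^d.
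\end{align*}
If $P'_\alpha$ is non-empty, the Brunn-Minkowski inequality gives $(\#P'_\alpha)^{1/d}\le\rho-b$. By the inequality of arithmetic and geometric means, we have in all cases
\begin{align}\label{amgm}
b\cdot\#P'_\alpha\le\frac{d^d}{(d+1)^{d+1}}\,\rho^{d+1}.
\end{align}

Among the subsets of $\mathbb{R}^d_{\ge0}$ of volume $\rho^d$, the integral of $|\beta|$ is smallest on the simplex $\{|\beta|\le h\}$, where $2h^d/d!=\rho^d$. Its mean value there is $dh/(d+1)$. Applying this to $P_\alpha+[0,1]^d$, and then using (\ref{amgm}) and Lemma~\ref{lem:uniform}, we obtain
\begin{align*}
\sum_{\beta\in P_\alpha}(|\beta|+d)
&\ge\frac{d}{d+1}\Bigl(\frac{d!}{2}\Bigr)^{1/d}\rho^{d+1}\\
&\ge d\,e_d\Bigl(\frac{d!}{2}\Bigr)^{1/d}b\cdot\#P'_\alpha\\
&\ge(1-o(1))\,\frac{d\,e_d\,k}{2^{1/d}(n+1)}\,\#P'_\alpha.
\end{align*}
We multiply by $\omega_\alpha$ and sum over $\alpha$. By (\ref{upper}) and (\ref{lower}), we have
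\begin{align*}
\frac{\mu}{k}\cdot\frac{\sum_{H_k}\omega_\alpha|\beta|}{\sum_{H_k}\omega_\alpha}
\ge d\cdot\frac{\mu\,e_d}{2^{1/d}(n+1)e_n}-o(1).
\end{align*}
The sequence $2^{1/d}/e_d$ is decreasing and $d\ge D+1$, so (\ref{mean}) follows from (\ref{mu}).

\begin{step}
There are a flag $V^*_\bullet$ and $w^*\in\mathbb{Q}^N$ such that $F(w^*)<z_k$ and $\jJ(V^*_\bullet,w^*)\subset I_Z$.
\end{step}

We take a basis $s_1,\ldots,s_N$ of $R_k$ with distinct initial exponents. For $\epsilon>0$, let $v$ be the valuation which is monomial in our coordinates, and gives $\zeta^\alpha\tau^\beta$ the weight $u(\alpha)+\epsilon|\beta|$. Its center is $y$, and
\begin{align*}
A(v)+\frac{\epsilon}{2}=A(u)+\epsilon d.
\end{align*}
If $\epsilon$ is small, then $v(s_i)=u(\alpha)+\epsilon|\beta|$ for $\nu(s_i)=(\alpha,\beta)$. We set
\begin{align*}
w^*_i=\frac{\mu}{k}v(s_i)-A(v)-\frac{\epsilon}{2}.
\end{align*}
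Then we have
\begin{align*}
F(w^*)=\frac1N\sum_{(\alpha,\beta)\in H_k}\omega_\alpha\exp\Bigl(\epsilon\Bigl(d-\frac{\mu}{k}|\beta|\Bigr)\Bigr).
\end{align*}
At $\epsilon=0$, the right hand side is at most $z_k$ by (\ref{upper}), and has negative derivative by (\ref{mean}). So $F(w^*)<z_k$ for a small rational $\epsilon>0$. This remains true after replacing the weights $u_j$ in the definition of $v$ by nearby rational numbers. Then $v$ is divisorial and $w^*$ is rational.

We order the basis so that $v(s_i)$ is non-increasing, and let $V^*_\bullet$ be the associated flag. By (\ref{value}), every germ $f$ of $\jJ(V^*_\bullet,w^*)$ at $y$ satisfies $v(f)>\epsilon/2$. The series $f|_W$ therefore has no constant term and no term in $\tau_d$ of degree one. This means that $f\in I_Z$.

\begin{step}
Specialization to $x$.
\end{step}

For $w^*\in\mathbb{Q}^N$ with $F(w^*)<z_k$, let $\Sigma(w^*)\subset\Hilb^2(X)$ be the set of $Z$ such that $\jJ(V^*_\bullet,w^*)\subset I_Z$ for some flag. It is Zariski closed, by Lemma~\ref{lem:closed} and the properness of the flag variety. By Step~3, these countably many closed sets cover $\zZ$, so one of them contains the closure of $\zZ$.

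This closure maps onto $W$. Hence it contains a tangent direction at $x$, which is killed by $dt$. For the corresponding flag, $\jJ(V^*_\bullet,w^*)$ is ramified. Thus $(V^*_\bullet,w^*)$ is admissible with $F(w^*)<z_k$, which contradicts the definition of $z_k$.
\end{proof}

\subsection{Cutting down the remaining dimensions}

\begin{prop}\label{prop:cut}
Let $1\le d\le n-1$, and let $\gamma>d\,2^{1/d}$ be a rational number. Let $\Delta\sim_{\mathbb{Q}}cL$ be an effective $\mathbb{Q}$-divisor such that $\jJ(\Delta)$ is ramified and $\dim_xV(\jJ(\Delta))\le d$. Then there is an effective $\Delta'\sim_{\mathbb{Q}}c'L$ with $c'\le c+\gamma$ which satisfies the following:

(i) If $d\ge2$, then $\jJ(\Delta')$ is ramified and $\dim_xV(\jJ(\Delta'))\le d-1$.

(ii) If $d=1$, then $\Delta'$ is good.
\end{prop}

\begin{proof}
The jumping numbers of $\Delta$ are rational and discrete, so there is a smallest $\lambda\in(0,1]$ for which $\jJ(\lambda\Delta)$ is ramified. Replacing $\Delta$ by $\lambda\Delta$, we may assume that $\jJ((1-\eta)\Delta)$ is not ramified for $0<\eta<1$. We may also assume that $\Delta$ itself does not satisfy the conclusion.

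We will construct a reduced union $W$ of one or two $d$-dimensional irreducible components of $V(\jJ(\Delta))$, a smooth pointed curve $(C,0)$, and a flat family $\{Z_s\}_{s\in C}$ of subschemes of length two in $V(\jJ(\Delta))$. They will have the following properties:
\begin{enumerate}
\item[(a)] The scheme $Z_0$ is supported at $x$ and contained in $V(t)$.
\item[(b)] For general $s$, every point $y\in Z_s$ is a smooth point of $W$, and lies on no other component of $V(\jJ(\Delta))$. Near $y$ we have $Z_s\subset V(\fq)$, where $\fq$ is generated by $d$ functions which restrict to local coordinates on $W$ centered at $y$.
\end{enumerate}

When $d=1$, let $T$ be the subscheme obtained from $V(\jJ(\Delta))$ by saturating its ideal with respect to $\fm_x$. As $\Delta$ is not good, $I_T$ is ramified. In particular $T$ is a Cohen-Macaulay curve at $x$. We distinguish two cases.

\begin{case}
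Either $d\ge2$, or $d=1$ and $t$ vanishes on a component of $T$ through $x$.
\end{case}

For $d\ge2$, let $W$ be any $d$-dimensional component of $V(\jJ(\Delta))$ through $x$. For $d=1$, let $W$ be the given component. Let $W^\circ$ be the set of smooth points of $W$ at which $t$ is regular, and which lie on no other component. The fibers of $t|_{W^\circ}$ have no isolated points. So the closure of
\begin{align*}
\{(y,y')\in W^\circ\times W^\circ : y\neq y',\ t(y)=t(y')\}
\end{align*}
contains the diagonal of $W^\circ$, hence contains $(x,x)$. We choose a curve in this set approaching $(x,x)$, and let $Z_s$ be the corresponding pairs of points. Their flat limit $Z_0$ satisfies (a), because each $Z_s$ lies in a fiber of $t$. Property (b) is clear.

\begin{case}
We have $d=1$, and $t$ vanishes on no component of $T$ through $x$.
\end{case}

In this case $t$ is a non-zero divisor in $\oO_{T,x}$. So the map of analytic germs $t\colon(T,x)\to(\mathbb{C},0)$ is finite and flat. Its degree is the length of $\oO_{T,x}/(t)$, which is at least two. Hence every nearby fiber contains a subscheme of length two, possibly non-reduced.

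It follows that the constructible set of length two subschemes of $T\setminus\{x\}$ which lie in a fiber of $t$ has a point supported at $x$ in its closure. We choose a curve in this set approaching such a point, and let $W$ be the union of the components swept out by the $Z_s$. Then (a) holds, and (b) holds with $\fq=(t-t(y))$.

\medskip
We now treat both cases together. After a finite base change, we may assume that the points of $Z_s$ are given by morphisms from $C$. Let $p\ge2$ be a large integer such that $p\gamma$ is an integer. A rank one torsion free sheaf on a component of $W$, twisted by $p\gamma L$, has at least $(p\gamma)^d/d!+O(p^{d-1})$ independent sections. Vanishing to order $pd+1$ at two smooth points imposes at most $2(pd)^d/d!+O(p^{d-1})$ conditions.

Since $\gamma^d>2d^d$, after shrinking $C$ around $0$ we obtain a family
\begin{align*}
\sigma_s\in H^0(W,p\gamma L|_W),\qquad s\in C,
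\end{align*}
such that $\sigma_s$ has order at least $pd+1$ at the points of $Z_s$ for general $s$, and $\sigma_0$ vanishes identically on no component of $W$. To see this, we solve the linear conditions over the function field of $C$, and scale the solution to be regular and non-zero at $0$. If $W$ has two components, we do so on each of them using sections which vanish on the other, and add the two solutions.

For large $p$, the sections $\sigma_s$ lift to a family $\widetilde{\sigma}_s$ on $X$, and $I_W(p\gamma L)$ is globally generated. Then $\fa_s=I_W+(\widetilde{\sigma}_s)$ is the base ideal of a linear subsystem of $|p\gamma L|$. We set $\delta=1/(p(pd+1))$. We fix a log resolution of $\Delta$, and choose a rational $0<\eta<1$ such that $\eta\ord_E(\Delta)\le\delta$ for every prime divisor $E$ on it. We claim that
\begin{align}\label{claim}
\jJ((1-\eta)\Delta;\fa_s^{1/p})\subset I_{Z_s}
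\end{align}
for general $s$.

Let $y\in Z_s$ and $\fq$ be as in (b). Near $y$ we have $\fa_s\subset I_W+\fq^{pd+1}$. By (\ref{sum}), the left hand side of (\ref{claim}) is contained in the sum of the ideals
\begin{align*}
\jJ((1-\eta)\Delta;I_W^{c_1}\fq^{(pd+1)c_2}),\qquad c_1+c_2=1/p.
\end{align*}
If $(pd+1)c_2\ge d$, this ideal is contained in $\jJ(\fq^d)=\fq$. Otherwise $c_1>\delta$, and it is contained in $\jJ((1-\eta)\Delta;I_W^\delta)$.

The latter ideal is contained in $\jJ(\Delta)$ near $y$. Indeed, a divisor $E$ on the resolution imposes a condition on $\jJ(\Delta)_y$ only if its center contains $y$ and lies in $V(\jJ(\Delta))$. By (b) the center then lies in $W$, so that $\delta\ord_E(I_W)\ge\eta\ord_E(\Delta)$. As $\jJ(\Delta)+\fq\subset I_{Z_s}$ near $y$, the claim follows.

By Lemma~\ref{lem:closed}, applied after clearing denominators, the inclusion (\ref{claim}) also holds for $s=0$. Let $G$ be a general member of the linear system with base ideal $\fa_0$, and set
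\begin{align*}
\Delta'=(1-\eta)\Delta+\frac1pG.
\end{align*}
Then $\jJ(\Delta')=\jJ((1-\eta)\Delta;\fa_0^{1/p})$, which is ramified by (a). It is contained in $I=\jJ((1-\eta)\Delta)$, and agrees with $I$ outside $V(\fa_0)$. The scheme $V(\fa_0)$ has dimension at most $d-1$. Since $I$ is not ramified, $V(I)$ has dimension at most one at $x$. This proves (i). For $d=1$ the scheme $V(\fa_0)$ is finite, which proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:intro}}
\begin{proof}
Suppose that (\ref{assum}) holds. We choose a rational $\mu$ satisfying (\ref{mu}), and rational numbers $\gamma_d>d\,2^{1/d}$, such that
\begin{align*}
\mu+\gamma_1+\cdots+\gamma_D<m.
\end{align*}
We start with the divisor given by Proposition~\ref{prop:small}, and apply Proposition~\ref{prop:cut} for $d=D,D-1,\ldots,1$. The result is a good divisor $\Delta\sim_{\mathbb{Q}}cL$ with $c<m$. By Lemma~\ref{lem:nadel}, there is a section $s$ of $K_X+mL$ with $s(x)=0$ and $ds(x)\notin\mathbb{C}\,dt(x)$.

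The function $t\in\fm_x$ was arbitrary. Any choice of it gives a section $s_1$ with $s_1(x)=0$ and $ds_1(x)\neq0$. Taking for $t$ a local equation of $s_1$, we obtain the second section.

It remains to check that $m\ge n+5n^{2/3}$ implies (\ref{assum}). We have $d\,2^{1/d}\le d+1$ and $\log e_d\ge1-1/(2d)$. So for $d\ge2$,
\begin{align*}
2^{1/d}\frac{e_n}{e_d}\le\exp\Bigl(\frac{6}{5d}\Bigr)\le1+\frac2d.
\end{align*}
We take $D=\lfloor n^{1/3}\rfloor$. Since $(D+1)^3\ge n+1$, the right hand side of (\ref{assum}) is at most
\begin{align*}
n+1+2(n+1)^{2/3}+\frac12n^{2/3}+\frac32n^{1/3}.
\end{align*}
If we subtract $n$ and divide by $n^{2/3}$, we obtain a decreasing function of $n$ whose value at $n=2$ is less than $5$.
\end{proof}

\begin{rmk}
The divisor $K_X+mL$ enters the proof only through Nadel vanishing in Lemma~\ref{lem:nadel}. Hence Theorem~\ref{thm:intro} also holds for $K_X+mL+P$, where $P$ is any nef divisor.
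\end{rmk}

\begin{rmk}\label{rmk:three}
To obtain a third tangent direction, one would replace $t$ by a pair of functions. The argument then fails in Case~2 of Proposition~\ref{prop:cut}, where we used the flatness of $T$ over the $t$-line. For instance, the projection of the curve $\{(s^3,s^4,s^5)\}\subset\mathbb{C}^3$ to the first two coordinates is ramified at the origin, but it is an embedding everywhere else. So the contracted tangent vector is not a limit of subschemes in nearby fibers. We do not know how to treat such curves.
\end{rmk}

\end{document}
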